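\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label={\rm(\arabic*)}}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rH}{\mathrm{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
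\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{index}

\title{Minimal surfaces of index one and arbitrary genus\\ in flat four-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  In a flat $3$--torus the Morse index of a closed minimal surface bounds its topology, by a theorem of Ros.
  In a flat $4$--torus a closed oriented minimal surface of index zero is holomorphic, by a theorem of Micallef.
  This article shows that, nevertheless, the index of a non-holomorphic minimal surface in a flat $4$--torus does not bound its topology.
  Every flat $4$--torus contains immersed oriented minimal surfaces of index exactly one of every genus $g \geq 4$,
  and immersed stable non-orientable minimal surfaces of every even Euler characteristic $\chi \leq -4$.
  None of them has branch points or is a multiple cover.
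\end{abstract}

\section{Introduction}

\subsection{Index and topology in flat tori}

For minimal surfaces in $3$--manifolds, topology forces instability.
The model case is that of a flat $3$--torus.
Ros \cite{Ros06} proved that a closed orientable non-flat minimal surface of genus $g$ immersed in such a torus satisfies
\begin{equation}
  \label{Eq_Ros}
  \ind \geq \frac{2g-3}{3}.
\end{equation}
His method applies to non-orientable surfaces as well, and shows that the stable ones have bounded topology.
Ambrozio, Carlotto, and Sharp \cite{ACS18} found a counterpart of \eqref{Eq_Ros} for hypersurfaces in flat tori of higher dimension.
Recently, Caniato \cite{Can26} established $g \leq 8 \ind + 1$ for closed orientable two-sided minimal surfaces in all $3$--manifolds of non-negative Ricci curvature.

In higher codimension, the genus of a minimal surface in a flat torus still bounds the index from above \cite{EM08}.
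A lower bound has to exclude holomorphic curves, which are stable whatever their genus.
In tori of large dimension there are further stable surfaces \cite{AM00}, and holomorphicity only follows from the stability of all finite covers \cite{LW26}.
Dimension four is special.
Micallef \cite{Mic84,Mic86} proved that every closed oriented minimal surface in a flat $4$--torus is either holomorphic with respect to a constant orthogonal complex structure or satisfies
\begin{equation}
  \label{Eq_Micallef}
  \ind \geq 1.
\end{equation}
Li, Wu, and Zhou \cite{LWZ26} have extended this dichotomy to all complete oriented minimal surfaces in $\bR^4$.

This leaves two questions about flat $4$--tori.
Does the index of a non-holomorphic oriented minimal surface have to grow with its genus, as in \eqref{Eq_Ros}?
Do stable non-orientable minimal surfaces, to which Micallef's theorem does not apply, have bounded topology?
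The answer to both questions is no, in every flat $4$--torus.

\subsection{Surfaces of small index and large genus}

Throughout, surfaces are closed and connected, and immersions have no branch points.
An immersion is \textbf{simple} if it does not factor through a covering map of degree greater than one.
The \textbf{index} of a minimal immersion is the Morse index of the second variation of area.
A minimal immersion of index zero is \textbf{stable}.

\begin{theorem}
  \label{Thm_IndexOne}
  Let $T = \bR^4/\Lambda$ be a flat torus.
  For every $g \geq 4$ there is a simple minimal immersion of the oriented surface of genus $g$ into $T$ whose index is exactly one.
\end{theorem}

These surfaces are unstable, so they are not holomorphic.
Hence \eqref{Eq_Micallef} is sharp in every flat $4$--torus and in every genus $g \geq 4$.

\begin{theorem}
  \label{Thm_Stable}
  Let $T = \bR^4/\Lambda$ be a flat torus.
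  For every $m \geq 2$ there is a simple stable minimal immersion of the non-orientable surface of Euler characteristic $-2m$ into $T$.
\end{theorem}

The closest precursors of these surfaces are Schwarz' P and D surfaces, which lie in $3$--tori, have genus three, and have index one by work of Ross \cite{Ross92}.
Branch points have to be excluded for the questions to be meaningful, because the genus can be raised at will by passing to branched covers.

\begin{remark}
  The surfaces are not claimed to be embedded, and the construction gives no bound on their area.
  It depends on the presence of non-zero periods.
  In particular, it says nothing about the corresponding questions for complete minimal surfaces in $\bR^4$.
\end{remark}

\subsection{Minimal surfaces near graph curves}

The surfaces in Theorem~\ref{Thm_IndexOne} consist of $2g-2$ pairs of pants joined by $3g-3$ long necks.
Each pair of pants is nearly holomorphic for its own complex structure on $\bR^4$, and adjacent complex structures induce opposite orientations.

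The index can be computed from the Hessian of the energy on Teichmüller space.
In the variables $\zeta_e \in \bC$ which stretch and twist the necks, this Hessian turns out to be the sum of a large positive semi-definite term and a small term of the form $\Re \sum_e \lambda_e\zeta_e^2$.
The latter has $3g-3$ negative directions, but only its restriction to the kernel of the former matters.
Moreover, the coefficients $\lambda_e$ can be prescribed.
The main point of this article is that, if the pairs of pants are arranged in a ladder, then for suitable $\lambda_e$ just one negative direction survives the restriction.
If $g$ is odd, then this direction is anti-invariant under a free orientation-reversing involution.
This leads to Theorem~\ref{Thm_Stable}.

The proof draws on several established techniques.
The energy on Teichmüller space goes back to Schoen and Yau \cite{SY79} and Sacks and Uhlenbeck \cite{SU82}.
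Its use in computing the index of minimal surfaces in flat tori from period matrices is due to Ejiri \cite{Eji02}; see also \cite{ES18}.
The construction of periodic minimal surfaces by opening nodes is due to Traizet \cite{Tra08}.
Closing up a surface by perturbing its periods to rational ones is a device found in the work of Arezzo and Pirola \cite{AP99}.

\section{The energy on Teichmüller space}
\label{Sec_Energy}

This section reduces the computation of the index to a finite-dimensional problem.
The material is known \cite{SY79,SU82,Eji02}; the short proof is included for completeness.

Let $S$ be an oriented surface of genus $g \geq 2$, and let $\cT$ be its Teichmüller space.
The projection $j \mapsto [j]$ from the space of complex structures on $S$ to $\cT$ is a smooth submersion \cite{EE69}.
An orientation-reversing diffeomorphism $\iota$ of $S$ acts on $\cT$ by $[j] \mapsto [-\iota^*j]$.
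A dot denotes the complex bilinear extension of the Euclidean inner product to $\bC^4$.

\begin{definition}
  Let $\xi \in \rH^1(S;\bR^4)$.
  For a complex structure $j$ on $S$, let $\phi_j$ be the unique $\bC^4$--valued holomorphic $1$--form with $[\Re\phi_j] = \xi$.
  The \textbf{energy} $E_\xi \colon \cT \to \bR$ is
  \[
    E_\xi([j]) := \frac12\int_S |\Re \phi_j|^2.
  \]
\end{definition}

The energy depends smoothly on $\xi$ and $[j]$.
By Hodge theory, it is the minimum of the Dirichlet integral $\frac12\int_S|\alpha|^2$ over all closed $1$--forms $\alpha$ representing $\xi$.

\begin{prop}
  \label{Prop_Reduction}
  Let $\xi \in \rH^1(S;\bR^4)$.
  Let $j$ be a complex structure on $S$, and set $\phi := \phi_j$.
  \begin{enumerate}
  \item
    $[j]$ is a critical point of $E_\xi$ if and only if $\phi\cdot\phi = 0$.
  \end{enumerate}
  Suppose that $\phi\cdot\phi = 0$, that $\phi$ vanishes nowhere, and that $\xi \in \rH^1(S;\Lambda)$ for a lattice $\Lambda \subset \bR^4$.
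  \begin{enumerate}[resume]
  \item
    The map $X := \Re\int\phi \colon S \to \bR^4/\Lambda$ is a minimal immersion.
    Its index equals the index of the Hessian of $E_\xi$ at $[j]$.
  \item
    Let $\iota$ be a free anti-holomorphic involution of $(S,j)$ with $X\circ\iota = X$.
    If the Hessian of $E_\xi$ at $[j]$ is non-negative on $\iota$--invariant tangent vectors,
    then the induced minimal immersion of $S/\iota$ is stable.
  \end{enumerate}
\end{prop}

\begin{proof}
  Since $\Re\phi$ minimises the Dirichlet integral, the derivative of $E_\xi$ can be computed by varying $j$ and keeping $\Re\phi$ fixed.
  In the direction of a Beltrami differential $\mu$, the result is a non-zero constant times $\Re\int_S \mu\,(\phi\cdot\phi)$.
  This implies (1).

  In the situation of (2), $X$ is a conformal harmonic immersion; hence it is minimal, and $\Area(X) = E_\xi([j])$.
  Let $Q$ be the second variation of area, regarded as a quadratic form on $C^\infty(S,\bR^4)$.
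  It only depends on the normal part of its argument.

  Given $V \in C^\infty(S,\bR^4)$, let $j_\sigma$ be the complex structure induced by the immersion $X+\sigma V$, and let $m(V) \in T_{[j]}\cT$ be the derivative of $[j_\sigma]$ at $\sigma = 0$.
  The map $m$ is linear.
  The area of $X+\sigma V$ is its Dirichlet integral with respect to $j_\sigma$.
  Therefore $\Area(X+\sigma V) \geq E_\xi([j_\sigma])$, with equality at $\sigma = 0$, and
  \begin{equation}
    \label{Eq_Comparison}
    Q(V) \geq \Hess E_\xi\,(m(V)).
  \end{equation}
  Hence $\ind Q \leq \ind \Hess E_\xi$.

  Conversely, let $W \subset T_{[j]}\cT$ be a subspace on which $\Hess E_\xi$ is negative definite.
  Choose a smooth family of complex structures $j_\zeta$, for small $\zeta \in W$, such that $j_0 = j$ and the derivative of $\zeta \mapsto [j_\zeta]$ at $0$ is the inclusion of $W$.
  The maps $X_\zeta := \Re\int\phi_{j_\zeta}$ satisfy $\Area(X_\zeta) \leq E_\xi([j_\zeta])$, with equality at $\zeta = 0$.
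  Thus the pull-back of $Q$ to $W$ is negative definite.
  This proves (2).

  If $V\circ\iota = V$, then $\iota$ fixes $[j_\sigma]$ and, therefore, $m(V)$.
  Thus (3) follows from \eqref{Eq_Comparison}.
\end{proof}

\section{The energy near a graph curve}
\label{Sec_GraphCurves}

The goal of this section is an exact formula for the Hessian of the energy on surfaces all of whose $3g-3$ necks are long.

\subsection{Opening nodes}

Let $\Gamma$ be a finite connected trivalent bipartite graph with $2n$ vertices.
Let $\cE$ be its set of edges, oriented from black to white.
Its space of cycles
\[
  H := \rH_1(\Gamma;\bR) = \Big\{ c \in \bR^\cE : \sum_{e \ni v} c_e = 0 \text{ for every vertex } v \Big\}
\]
has dimension $g := n+1$, and $\#\cE = 3g-3$.

\begin{definition}
  \label{Def_Plumbing}
  For every vertex of $\Gamma$ take a Riemann sphere with three marked points, one for each adjacent edge.
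  For every $e \in \cE$ choose holomorphic coordinates $z_e$ and $w_e$ centred at the corresponding points of the black and the white sphere, such that the discs $\{|z_e| < 2\}$ and $\{|w_e| < 2\}$ are all disjoint.
  For small $t \in \bC^\cE$, the curve $\Sigma_t$ is obtained by replacing each such pair of discs with the \textbf{neck}
  \[
    \{ (z_e,w_e) : |z_e| < 2,\ |w_e| < 2,\ z_ew_e = t_e \}.
  \]
  The nodal curve $\Sigma_0$ is the \textbf{graph curve} of $\Gamma$.
\end{definition}

The curves $\Sigma_t$ form a proper family of stable curves of genus $g$, and $\Sigma_t$ is smooth if no $t_e$ vanishes.
Let $\omega$ be the relative dualising sheaf.
The spaces $\rH^0(\Sigma_t,\omega)$ and $\rH^0(\Sigma_t,\omega^2)$ are the fibres of holomorphic vector bundles of rank $g$ and $3g-3$ respectively \cite[Chapter X]{ACG11}.
On the neck $e$, a section $\eta$ of $\omega^d$ has an expansion
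\begin{equation}
  \label{Eq_Laurent}
  \eta = \Big( \Res_e\eta + \sum_{\nu \geq 1} \alpha_{e,\nu}\, z_e^\nu + \sum_{\nu \geq 1} \beta_{e,\nu}\, w_e^\nu \Big)\Big(\frac{\rd z_e}{z_e}\Big)^d,
\end{equation}
where $\rd z_e/z_e = -\rd w_e/w_e$.
If $\eta$ depends holomorphically on $t$, then so do the coefficients.

\begin{prop}
  \label{Prop_Residues}
  For small $t$ the maps
  \[
    \Res \colon \rH^0(\Sigma_t,\omega) \to H\otimes\bC
    \quad\text{and}\quad
    \Res \colon \rH^0(\Sigma_t,\omega^2) \to \bC^\cE
  \]
  are isomorphisms.
\end{prop}

\begin{proof}
  The first map takes values in $H\otimes\bC$ by Cauchy's theorem.
  On each component of $\Sigma_0$ the sheaf $\omega$ has degree one.
  Therefore, a section of $\omega$ or $\omega^2$ which vanishes at the three nodes vanishes on that component.
  Thus both maps are injective for $t = 0$, and hence for small $t$.
  They are bijective for dimension reasons.
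\end{proof}

For $r \in H\otimes\bC$ or $r \in H\otimes\bC^4$, let $\eta_{t,r}$ be the scalar or $\bC^4$--valued section of $\omega$ over $\Sigma_t$ with $\Res\eta_{t,r} = r$.

\subsection{The Hessian of the energy}

Near a small $t \in (\bC^\times)^\cE$ use the coordinates $s_e = \log t_e$, and identify the curves $\Sigma_t$ with a fixed surface $S$ by a smooth local trivialisation.
This defines a holomorphic map $s \mapsto [\Sigma_t] \in \cT$.
Bilinear forms on $H$ are extended complex bilinearly.
If both arguments lie in $H\otimes\bC^4$, then the sum over the four components is understood.

\begin{prop}[{cf.~\cite[Chapter III]{Fay73}}]
  \label{Prop_Periods}
  There is a holomorphic map $R$ from a neighbourhood of $0 \in \bC^\cE$ to the space of bilinear forms on $H\otimes\bC$ with the following property.
  Near every small $t \in (\bC^\times)^\cE$ there is a constant real bilinear form $M$ such that
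  \[
    P(c,r) := \sum_{e \in \cE} s_e c_e r_e + R(t)(c,r) + iM(c,r)
  \]
  satisfies:
  \begin{enumerate}
  \item
    $P/2\pi i$ is a period matrix of $\Sigma_t$.
    In particular, $P$ is symmetric, and $Y := -\Re P$ is positive definite on $H$.
  \item
    The periods of $\Re\eta_{t,r}$ over a fixed basis of $\rH_1(S;\bZ)$ are the components of $-2\pi\Im r$ and $\Re P(\,\cdot\,,r)$.
  \item
    $\frac12\int_{\Sigma_t}|\Re\eta_{t,r}|^2 = \pi Y(r,\bar r)$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Choose a spanning tree of $\Gamma$.
  Let $f_1,\dots,f_g$ be the remaining edges, and let $c_1,\dots,c_g \in H$ be the corresponding fundamental cycles.
  Let $A_k$ be the circle $|z_{f_k}| = 1$.
  Let $B_k$ be a lift of $c_k$ made of fixed paths outside the unit discs and of paths across the necks between $z_e = 1$ and $w_e = 1$.

  The integral of $\eta_{t,r}$ over $A_k$ is $2\pi i\, r_{f_k}$.
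  By \eqref{Eq_Laurent}, its integral along a suitable path from $z_e = 1$ to $w_e = 1$ is
  \[
    s_e r_e - \sum_{\nu\geq1} \frac{1-t_e^\nu}{\nu}\,(\alpha_{e,\nu}+\beta_{e,\nu}).
  \]
  The series and the integrals along the fixed paths are holomorphic near $t = 0$.
  This defines $R$ such that
  \[
    \int_{B_k}\eta_{t,r} = \sum_{e\in\cE} s_e (c_k)_e\, r_e + R(t)(c_k,r).
  \]

  After adding integer combinations of the $A_l$ to the $B_k$, these cycles form a symplectic basis of $\rH_1(S;\bZ)$.
  This accounts for $iM$, and gives (2).
  Assertions (1) and (3) follow from Riemann's bilinear relations.
\end{proof}

For $\zeta \in \bC^\cE$ let $D_\zeta$ be the derivative in the direction $\zeta$ in the coordinates $s$.
Set $\partial_e := \partial/\partial t_e$.
Then
\begin{equation}
  \label{Eq_DP}
  D_\zeta P\,(c,r) = \sum_{e\in\cE} \zeta_e\big( c_e r_e + t_e\,\partial_eR\,(c,r) \big).
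\end{equation}
Let $\|\cdot\|_{Y^{-1}}$ be the norm on $H^*\otimes\bR^4$ dual to $Y$.

\begin{prop}
  \label{Prop_Hessian}
  Let $t \in (\bC^\times)^\cE$ be small and let $r \in H\otimes\bC^4$.
  Suppose that $\phi := \eta_{t,r}$ satisfies $\phi\cdot\phi = 0$, and set $\xi := [\Re\phi]$.
  Regarded as a function of $s$, the energy satisfies
  \begin{align*}
    \frac1\pi \Hess E_\xi\,(\zeta)
    &=
      2\,\big\| \Re D_\zeta P\,(\,\cdot\,,r) \big\|_{Y^{-1}}^2
      - \Re\sum_{e\in\cE} (r_e\cdot r_e)\,\zeta_e^2 \\
    &\quad
      + \Re\sum_{e,f\in\cE} t_et_f\,\partial_e\partial_fR\,(r,r)\,\zeta_e\zeta_f.
  \end{align*}
\end{prop}

\begin{proof}
  Move along the line $s+\sigma\zeta$, and let $r = x+iy$ vary such that $[\Re\eta_{t,r}] = \xi$ throughout.
  Dots above symbols denote derivatives in $\sigma \in \bR$.
  Write $P = -Y+iZ$.
  By Proposition~\ref{Prop_Periods}~(2), $y$ and $\Re Pr = -Yx-Zy$ are constant.
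  Hence
  \[
    \dot r = \dot x
    \quad\text{and}\quad
    Y\dot x = -\dot Yx-\dot Zy = \Re\dot Pr.
  \]
  By Proposition~\ref{Prop_Periods}~(3), $E_\xi/\pi = Y(x,x)+Y(y,y)$.
  Therefore,
  \begin{align*}
    \dot E_\xi/\pi
    &= \dot Y(x,x)+\dot Y(y,y)+2Y(x,\dot x) \\
    &= -\dot Y(x,x)+\dot Y(y,y)-2\dot Z(x,y)
      = \Re\dot P(r,r).
  \end{align*}
  Differentiating once more gives
  \begin{equation}
    \label{Eq_SecondDerivative}
    \ddot E_\xi/\pi
    = \Re\ddot P(r,r) + 2\Re\dot P(\dot x,r)
    = \Re\ddot P(r,r) + 2\,\|\Re\dot Pr\|_{Y^{-1}}^2.
  \end{equation}

  By Proposition~\ref{Prop_Reduction}~(1), $\dot E_\xi$ vanishes at $\sigma = 0$ for every $\zeta \in \bC^\cE$.
  By \eqref{Eq_DP}, this means that
  \[
    t_e\,\partial_eR\,(r,r) = -r_e\cdot r_e
    \quad\text{for every } e \in \cE.
  \]
  It remains to insert this identity and
  \[
    \ddot P = \sum_{e} t_e\,\partial_eR\;\zeta_e^2 + \sum_{e,f} t_et_f\,\partial_e\partial_fR\;\zeta_e\zeta_f
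  \]
  into \eqref{Eq_SecondDerivative}.
\end{proof}

\section{The ladder}
\label{Sec_Ladder}

This section specifies a graph and a null form on its graph curve, deforms the latter to smooth curves, and determines the signature of the Hessian there.
Fix $n \geq 3$ and set
\[
  \delta := \pi/n.
\]
Both $\cos\delta$ and $\sin\delta$ are non-zero.

\subsection{A null form on the graph curve}

\begin{definition}
  The \textbf{ladder} is the graph $\Gamma$ with black vertices $v_k$, white vertices $v_k'$, and edges
  \[
    e_k = v_kv_k', \quad
    e_k^+ = v_{k+1}v_k', \quad
    e_k^- = v_kv_{k+1}'
    \qquad (k \in \bZ/n\bZ).
  \]
\end{definition}

The cycles
\[
  \square_k := e_k+e_{k+1}-e_k^+-e_k^-
  \quad (k \in \bZ/n\bZ)
  \qquad\text{and}\qquad
  \ell := \sum_{k \in \bZ/n\bZ} (e_k^- - e_k)
\]
form a basis of $H$.
Indeed, there are $n+1$ of them, and $\square_k$ is the only one which contains $e_k^+$.

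Set
\[
  a(\theta) := (\cos\theta,\sin\theta,0,0)
  \quad\text{and}\quad
  b(\theta) := (0,0,\cos\theta,\sin\theta).
\]
By the addition theorems, there is an isomorphism $\bC^2\otimes\bC^2 \cong \bC^4$ with
\[
  (\cos\theta,\sin\theta)\otimes(\cos\theta',\sin\theta') \mapsto b(\theta-\theta') + i\,a(\theta+\theta').
\]
The two spaces are identified from now on.
The vector on the right-hand side is null for all $\theta,\theta' \in \bR$.
Consequently, every decomposable tensor is null.
For $k,l \in \bZ$ set
\[
  u_k := (\cos k\delta,\sin k\delta)
  \quad\text{and}\quad
  N_{k,l} := u_k\otimes u_l = b\big((k-l)\delta\big) + i\,a\big((k+l)\delta\big).
\]
Then $N_{k+n,l+n} = N_{k,l}$.
The vectors $u_k$ and $u_l$ are linearly independent unless $k \equiv l \bmod n$.

\begin{definition}
  Define $r^\circ \in (\bC^4)^\cE$ by
  \[
    r^\circ_{e_k} := -2\cos\delta\; N_{k,k}, \quad
    r^\circ_{e_k^+} := N_{k+1,k}, \quad
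    r^\circ_{e_k^-} := N_{k,k+1}.
  \]
\end{definition}

Since $u_{k-1}+u_{k+1} = 2\cos\delta\;u_k$, the three vectors at each vertex add up to zero; that is, $r^\circ \in H\otimes\bC^4$.
They span the null planes
\[
  \Pi_{v_k} := u_k\otimes\bC^2
  \quad\text{and}\quad
  \Pi_{v_k'} := \bC^2\otimes u_k
\]
respectively.
Set $\phi^\circ := \eta_{0,r^\circ}$.
On the sphere belonging to a vertex $v$, the form $\phi^\circ$ takes values in $\Pi_v$, and its components span the two-dimensional space of sections of the degree one bundle $\omega$.
Therefore, $\phi^\circ$ vanishes nowhere as a section of $\omega\otimes\bC^4$, and
\begin{equation}
  \label{Eq_Lines}
  \text{$[\phi^\circ]$ maps the sphere of $v$ isomorphically onto the line $\bP\Pi_v \subset \bC P^3$.}
\end{equation}

\begin{prop}
  \label{Prop_Open}
  There is a neighbourhood $U$ of $(0,r^\circ)$ in $\bC^\cE\times(H\otimes\bC^4)$ such that for every $(t,r) \in U$:
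  \begin{enumerate}
  \item
    The form $\eta_{t,r}$ vanishes nowhere.
  \item
    The map $[\eta_{t,r}] \colon \Sigma_t \to \bC P^3$ has a fibre consisting of exactly one point.
  \end{enumerate}
\end{prop}

\begin{proof}
  Assertion (1) holds at $(0,r^\circ)$.
  It is an open condition because the family of curves is proper.

  The lines $\bP\Pi_{v_k}$ are pairwise disjoint, and each line $\bP\Pi_{v_l'}$ meets $\bP\Pi_{v_0}$ in one point.
  By \eqref{Eq_Lines}, there is a smooth point $p$ of $\Sigma_0$ on the sphere of $v_0$ which is the only preimage of $[\phi^\circ](p)$, and $[\phi^\circ]$ is an immersion at $p$.
  Fix a small open disc $D$ around $p$.
  For $(t,r)$ near $(0,r^\circ)$ the map $[\eta_{t,r}]$ is injective on $D$.
  By properness, it does not take the value $[\eta_{t,r}](p)$ on $\Sigma_t\setminus D$.
\end{proof}

\subsection{Deformation of the null form}

Define $L \colon \bC^\cE \to H^*\otimes\bC^4$ by
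\[
  L\zeta\,(c) := \sum_{e\in\cE} c_e\,\zeta_e\, r^\circ_e.
\]

\begin{lemma}
  \label{Lem_Injective}
  The map $L$ is injective.
\end{lemma}

\begin{proof}
  The vectors $N_{k,k}$, $N_{k+1,k+1}$, $N_{k+1,k}$, $N_{k,k+1}$ form a basis of $\bC^4$.
  Hence $L\zeta\,(\square_k) = 0$ forces $\zeta$ to vanish on the four edges of $\square_k$.
  Every edge belongs to some $\square_k$.
\end{proof}

\begin{prop}
  \label{Prop_Deformation}
  There are a holomorphic map $t \mapsto r(t) \in H\otimes\bC^4$, defined near $0 \in \bC^\cE$, and $\kappa \in (\bC^\times)^\cE$ such that:
  \begin{enumerate}
  \item
    $r(0) = r^\circ$, and $\phi_t := \eta_{t,r(t)}$ satisfies $\phi_t\cdot\phi_t = 0$.
  \item
    For every $e \in \cE$,
    \[
      r_e(t)\cdot r_e(t) = -\kappa_et_e + O(|t|^2).
    \]
  \end{enumerate}
\end{prop}

\begin{proof}
  Consider the holomorphic map $F(t,r) := \Res(\eta_{t,r}\cdot\eta_{t,r}) \in \bC^\cE$.
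  In terms of the expansion \eqref{Eq_Laurent} of $\eta_{t,r}$,
  \begin{equation}
    \label{Eq_F}
    F_e(t,r) = r_e\cdot r_e + 2\sum_{\nu\geq1} t_e^\nu\; \alpha_{e,\nu}\cdot\beta_{e,\nu}.
  \end{equation}
  In particular, $F(0,r^\circ) = 0$.
  The derivative of $F$ in $r$ at this point is $\rho \mapsto (2r^\circ_e\cdot\rho_e)_{e\in\cE}$.
  Its transpose is $2L$, so it is surjective by Lemma~\ref{Lem_Injective}.
  Let $K^\perp$ be the Hermitian orthogonal complement of its kernel $K$.
  By the implicit function theorem, for small $t$ there is a unique $r(t) \in r^\circ+K^\perp$ near $r^\circ$ with $F(t,r(t)) = 0$.
  Proposition~\ref{Prop_Residues} then gives (1).

  By \eqref{Eq_F}, (2) holds with $\kappa_e := 2\,\alpha_{e,1}\cdot\beta_{e,1}$, where the coefficients are those of $\phi^\circ$.
  It remains to show that $\kappa_e \neq 0$.
  Let $v$ and $v'$ be the black and the white vertex of $e$.
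  By \eqref{Eq_Lines},
  \[
    \Pi_v = \langle r^\circ_e,\alpha_{e,1}\rangle
    \quad\text{and}\quad
    \Pi_{v'} = \langle r^\circ_e,\beta_{e,1}\rangle.
  \]
  These null planes are distinct.
  If $\kappa_e$ vanished, then $\Pi_v+\Pi_{v'}$ would be a three-dimensional null subspace of $\bC^4$, which is impossible.
\end{proof}

\subsection{The signature of the Hessian}

Define $\lambda \in \bR^\cE$ by
\[
  \lambda_{e_k} := 9
  \quad\text{and}\quad
  \lambda_{e_k^\pm} := -1.
\]
For small $\epsilon > 0$ define $t(\epsilon) \in (\bC^\times)^\cE$ and $\xi(\epsilon) \in \rH^1(\Sigma_{t(\epsilon)};\bR^4)$ by
\[
  t_e(\epsilon) := \epsilon\lambda_e/\kappa_e
  \quad\text{and}\quad
  \xi(\epsilon) := [\Re\phi_{t(\epsilon)}].
\]
Consider the real hyperplane
\[
  W := \Big\{ \zeta \in \bC^\cE : \sum_{k \in \bZ/n\bZ} \Im\zeta_{e_k} = 0 \Big\}.
\]

\begin{prop}
  \label{Prop_Signature}
  If $\epsilon > 0$ is sufficiently small, then:
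  \begin{enumerate}
  \item
    The functions $s_e$ are local coordinates on $\cT$ at $[\Sigma_{t(\epsilon)}]$.
  \item
    The Hessian of $E_{\xi(\epsilon)}$ at the critical point $[\Sigma_{t(\epsilon)}]$ is positive definite on $W$.
  \item
    This Hessian is non-degenerate and has index one.
  \end{enumerate}
\end{prop}

This is a consequence of Proposition~\ref{Prop_Hessian} and the following computation, which is the reason for choosing the ladder.
Set
\[
  \fq(\zeta) := \Re\sum_{e\in\cE}\lambda_e\zeta_e^2.
\]

\begin{lemma}
  \label{Lem_Model}
  The kernel of the real linear map $\Re L \colon \bC^\cE \to H^*\otimes\bR^4$ has the following properties:
  \begin{enumerate}
  \item
    The form $\fq$ is positive definite on $W\cap\ker\Re L$.
  \item
    There is a $\zeta^* \in \ker\Re L$ with $\fq(\zeta^*) < 0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Write $\zeta_{e_k} = p_k+iq_k$ and $\zeta_{e_k^\pm} = p_k^\pm+iq_k^\pm$.
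  Then
  \[
    \fq(\zeta) = 9\sum_k (p_k^2-q_k^2) + \sum_{k,\pm}\big((q_k^\pm)^2-(p_k^\pm)^2\big)
  \]
  and
  \begin{align*}
    \Re L\zeta\,(\square_k)
    &=
      -2\cos\delta\,(p_k+p_{k+1})\,b(0) - p_k^+\,b(\delta) - p_k^-\,b(-\delta) \\
    &\quad
      + 2\cos\delta\,\big( q_k\,a(2k\delta) + q_{k+1}\,a((2k+2)\delta) \big) \\
    &\quad
      + (q_k^++q_k^-)\,a((2k+1)\delta).
  \end{align*}
  Decompose this vector in the orthonormal basis $b(0)$, $b(\pi/2)$, $a((2k+1)\delta)$, $a((2k+1)\delta+\pi/2)$.
  It vanishes if and only if
  \begin{equation}
    \label{Eq_Constraints}
    p_k^+ = p_k^- = -(p_k+p_{k+1}), \quad
    q_k = q_{k+1}, \quad
    q_k^++q_k^- = -4\cos^2\delta\; q_k.
  \end{equation}

  Let $\zeta \in W\cap\ker\Re L$.
  The $q_k$ are equal and add up to zero; hence they vanish.
  Therefore,
  \begin{align*}
    \fq(\zeta)
    &= 9\sum_k p_k^2 - 2\sum_k (p_k+p_{k+1})^2 + \sum_{k,\pm}(q_k^\pm)^2 \\
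    &\geq \sum_k p_k^2 + \sum_{k,\pm}(q_k^\pm)^2.
  \end{align*}
  By \eqref{Eq_Constraints}, the right-hand side vanishes only if $\zeta = 0$.
  This proves (1).

  Define $\zeta^*$ by $p_k = p_k^\pm = 0$, $q_k = 1$, and $q_k^\pm = -2\cos^2\delta$.
  It satisfies \eqref{Eq_Constraints}.
  Since the $n$--th roots of unity add up to zero,
  \[
    \Re L\zeta^*(\ell) = \sum_k \big( 2\cos^2\delta\; a((2k+1)\delta) - 2\cos\delta\; a(2k\delta) \big) = 0.
  \]
  Thus $\zeta^* \in \ker\Re L$.
  Finally, $\fq(\zeta^*) = n(8\cos^4\delta-9) < 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Signature}]
  Set $t := t(\epsilon)$ and $r := r(t)$.
  In the following, $c,C > 0$ denote constants independent of $\epsilon$.
  Since $t = O(\epsilon)$ and $r = r^\circ+O(\epsilon)$, \eqref{Eq_DP} gives
  \begin{equation}
    \label{Eq_DPL}
    \big| D_\zeta P\,(\,\cdot\,,r) - L\zeta \big| \leq C\epsilon|\zeta|.
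  \end{equation}
  By Lemma~\ref{Lem_Injective}, $\zeta \mapsto D_\zeta P$ is injective for small $\epsilon$.
  The period matrix is a function on $\cT$, so the map $s \mapsto [\Sigma_t]$ is an immersion.
  Since $\#\cE = \dim_\bC\cT$, this proves (1).

  By Propositions~\ref{Prop_Hessian} and~\ref{Prop_Deformation},
  \[
    \frac{1}{\pi\epsilon}\Hess E_{\xi(\epsilon)}(\zeta)
    = \frac2\epsilon\,\big\|\Re D_\zeta P\,(\,\cdot\,,r)\big\|_{Y^{-1}}^2 + \fq(\zeta) + O(\epsilon|\zeta|^2).
  \]
  The formula for $P$ shows that the eigenvalues of $Y$ lie between $c\log(1/\epsilon)$ and $C\log(1/\epsilon)$.
  Together with \eqref{Eq_DPL}, this yields
  \[
    \frac{1}{\pi\epsilon}\Hess E_{\xi(\epsilon)}(\zeta)
    \geq \frac{c}{\epsilon\log(1/\epsilon)}\,|\Re L\zeta|^2 + \fq(\zeta) - C\epsilon|\zeta|^2
  \]
  for every $\zeta \in \bC^\cE$, and
  \[
    \frac{1}{\pi\epsilon}\Hess E_{\xi(\epsilon)}(\zeta^*) \leq \fq(\zeta^*) + C\epsilon.
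  \]

  By Lemma~\ref{Lem_Model}~(1) and the compactness of the unit sphere of $W$, there is an $A > 0$ such that $A\,|\Re L\zeta|^2+\fq(\zeta)$ is positive definite on $W$.
  Since $\epsilon\log(1/\epsilon) \to 0$, the first inequality implies (2).
  By Lemma~\ref{Lem_Model}~(2) and the second inequality, the Hessian takes a negative value.
  A quadratic form which is positive definite on a hyperplane and takes a negative value is non-degenerate of index one.
  This proves (3).
\end{proof}

\subsection{An anti-holomorphic involution}
\label{Sec_Involution}

Suppose that $n = 2m$ is even.
The shift $k \mapsto k+m$ is an involution $\tau$ of the ladder which preserves the colours and fixes no vertex and no edge.
Make the choices in Definition~\ref{Def_Plumbing} such that the sphere of $\tau v$, with its marked points and coordinates, is the complex conjugate of the sphere of $v$.
For a family $x = (x_e)_{e\in\cE}$ of numbers or vectors define $x^\dagger$ by
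\[
  x^\dagger_e := \overline{x_{\tau e}}.
\]
Complex conjugation of the spheres extends over the necks to anti-holomorphic isomorphisms
\[
  \iota_t \colon \Sigma_t \to \Sigma_{t^\dagger}.
\]
If $t^\dagger = t$, then $\iota_t$ is an involution of $\Sigma_t$.
It is free because $\tau$ moves every sphere and every neck.

\begin{prop}
  \label{Prop_Involution}
  Let $\epsilon$ be as in Proposition~\ref{Prop_Signature}.
  \begin{enumerate}
  \item
    $t(\epsilon)^\dagger = t(\epsilon)$, and $\iota := \iota_{t(\epsilon)}$ satisfies $\iota^*\xi(\epsilon) = \xi(\epsilon)$.
  \item
    In the local coordinates $\zeta$ on $\cT$ given by $t_e = t_e(\epsilon)\exp\zeta_e$, the action of $\iota$ is $\zeta \mapsto \zeta^\dagger$.
  \item
    If $\zeta^\dagger = \zeta$, then $\zeta \in W$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Comparing residues shows that
  \begin{equation}
    \label{Eq_Equivariance}
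    \iota_t^*\eta_{t^\dagger,r^\dagger} = \overline{\eta_{t,r}}.
  \end{equation}
  Hence $F(t^\dagger,r^\dagger) = F(t,r)^\dagger$.
  Since $2m\delta = \pi$, the vector $N_{k+m,l+m}$ is the complex conjugate of $N_{k,l}$; that is, $(r^\circ)^\dagger = r^\circ$.
  Therefore, the anti-linear isometry $\dagger$ preserves the subspaces $K$ and $K^\perp$ from the proof of Proposition~\ref{Prop_Deformation}.
  By uniqueness, $r(t^\dagger) = r(t)^\dagger$.
  Proposition~\ref{Prop_Deformation}~(2) then gives $\kappa^\dagger = \kappa$.
  As $\lambda^\dagger = \lambda$, it follows that $t(\epsilon)^\dagger = t(\epsilon)$.
  By \eqref{Eq_Equivariance}, $\iota$ preserves $\Re\phi_{t(\epsilon)}$.
  This proves (1).

  The maps $\iota_t$ depend continuously on $t$.
  For $t$ near $t(\epsilon)$ they are, therefore, isotopic to $\iota$ as diffeomorphisms of $S$.
  Thus $\iota$ sends $[\Sigma_t]$ to $[\Sigma_{t^\dagger}]$, which is (2).

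  If $\zeta^\dagger = \zeta$, then $\Im\zeta_{e_{k+m}} = -\Im\zeta_{e_k}$ for every $k$.
  This implies (3).
\end{proof}

\section{Proofs of Theorem~\ref{Thm_IndexOne} and Theorem~\ref{Thm_Stable}}

It remains to move the periods into the given lattice.
Fix $n \geq 3$.
Fix $\epsilon > 0$ so small that Proposition~\ref{Prop_Signature} holds and that $(t(\epsilon),r(t(\epsilon)))$ is an interior point of the set $U$ from Proposition~\ref{Prop_Open}.
Let $S$ be the surface underlying $\Sigma_{t(\epsilon)}$.
It has genus $n+1$.

\begin{prop}
  \label{Prop_Perturbation}
  There is an open neighbourhood $O \subset \rH^1(S;\bR^4)$ of $\xi(\epsilon)$ such that for every $\xi \in O$:
  \begin{enumerate}
  \item
    $E_\xi$ has a unique critical point $[\Sigma_t]$ near $[\Sigma_{t(\epsilon)}]$.
  \item
    The Hessian of $E_\xi$ at this point has index one, and is positive definite on $W$.
  \item
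    The holomorphic form $\phi$ on $\Sigma_t$ with $[\Re\phi] = \xi$ satisfies $\phi\cdot\phi = 0$ and vanishes nowhere.
    The map $[\phi] \colon \Sigma_t \to \bC P^3$ has a fibre consisting of exactly one point.
  \end{enumerate}
\end{prop}

\begin{proof}
  The critical point of $E_{\xi(\epsilon)}$ is non-degenerate.
  Hence the implicit function theorem gives (1), with $t$ depending continuously on $\xi$.
  Assertion (2) follows from Proposition~\ref{Prop_Signature} by continuity.
  The residues $r = \Res\phi$ also depend continuously on $\xi$, so that $(t,r) \in U$ if $O$ is small.
  Propositions~\ref{Prop_Reduction}~(1) and~\ref{Prop_Open} now imply (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_IndexOne}]
  Set $n := g-1$.
  Write $\xi_1,\dots,\xi_4$ for the components of $\xi \in \rH^1(S;\bR^4)$.
  The condition $\xi_1\cup\xi_2 \neq 0$ is open and dense, and $\rH^1(S;\Lambda\otimes\bQ)$ is dense.
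  Choose $\xi \in O\cap\rH^1(S;\Lambda\otimes\bQ)$ with $\xi_1\cup\xi_2 \neq 0$, and a positive integer $d$ with $d\xi \in \rH^1(S;\Lambda)$.
  Let $\Sigma_t$ and $\phi$ be as in Proposition~\ref{Prop_Perturbation}.
  Since $E_{d\xi} = d^2E_\xi$, Proposition~\ref{Prop_Reduction}~(2) shows that
  \[
    X := d\,\Re\int\phi \colon \Sigma_t \to T
  \]
  is a minimal immersion of index one.

  Suppose that $X$ factors through a covering map $\Sigma_t \to \Sigma'$.
  Since $\xi_1\cup\xi_2 \neq 0$, the class $X_*[\Sigma_t]$ is non-zero.
  Hence $\rH_2(\Sigma';\bZ) \neq 0$, and $\Sigma'$ is orientable.
  The map $[\phi]$ records the oriented tangent planes of $X$, so it factors through $\Sigma'$ as well.
  By Proposition~\ref{Prop_Perturbation}~(3), the covering map has degree one.
  Thus $X$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Stable}]
  Set $n := 2m$, and make the symmetric choices of Section~\ref{Sec_Involution}.
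  The subspace of $\iota$--invariant classes in $\rH^1(S;\bR)$ is defined over $\bQ$, and $\xi(\epsilon)$ is $\iota$--invariant.
  Hence there is an $\iota$--invariant $\xi \in O\cap\rH^1(S;\Lambda\otimes\bQ)$.
  Choose a positive integer $d$ with $d\xi \in \rH^1(S;\Lambda)$, and let $\Sigma_t$ and $\phi$ be as in Proposition~\ref{Prop_Perturbation}.

  The function $E_\xi$ is $\iota$--invariant.
  By uniqueness, $\iota$ fixes its critical point $[\Sigma_t]$.
  By Proposition~\ref{Prop_Involution}~(2), $t^\dagger = t$.
  Thus $\iota_t$ is a free anti-holomorphic involution of $\Sigma_t$.
  Being isotopic to $\iota$, it preserves $\xi$ and, hence, its harmonic representative $\Re\phi$.

  It follows that the map $X_0 := d\,\Re\int\phi \colon \Sigma_t \to T$ satisfies $X_0\circ\iota_t = X_0+x$ for some $x \in T$.
  Since $\iota_t$ is an involution, $2x = 0$.
  Therefore, $X := 2X_0$ descends to a minimal immersion of the non-orientable surface $\Sigma_t/\iota_t$.
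  The Euler characteristic of this surface is $1-g = -2m$.

  By Proposition~\ref{Prop_Involution}, the $\iota$--invariant tangent vectors to $\cT$ at $[\Sigma_t]$ lie in $W$.
  By Proposition~\ref{Prop_Perturbation}~(2) and Proposition~\ref{Prop_Reduction}~(3), the immersion of $\Sigma_t/\iota_t$ is stable.

  Suppose that it factors through a covering map $\Sigma_t/\iota_t \to \Sigma'$.
  Then $\Sigma'$ is non-orientable.
  The covering map lifts to an orientation-preserving covering map of the same degree between the orientation double covers, and $[\phi]$ factors through this lift.
  By Proposition~\ref{Prop_Perturbation}~(3), the degree is one.
\end{proof}

\end{document}
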